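\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Col}{{\rm Col}}
\newcommand{\Hull}{{\rm Hull}}
\newcommand{\otp}{{\rm otp}}
\newcommand{\dom}{{\rm dom}}
\newcommand{\CC}{{\rm CC}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\pf}{\par\noindent\emph{Proof}. \newline}
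\newcommand{\qedref}[1]{\par\hfill$\square_{\ref{#1}}$\par\medskip}

\title{Magidor cardinals and the infinite Chang conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the infinite Chang conjecture
$(\ldots,\aleph_3,\aleph_2,\aleph_1)\twoheadrightarrow(\ldots,\aleph_2,\aleph_1,\aleph_0)$
is consistent relative to the axiom I2. Its restriction to four cardinals already settles a problem of Foreman. In our model $\aleph_\omega$ is a Magidor cardinal in the sharpest form allowed by the theorem of Erd\H{o}s and Hajnal.
\end{abstract}

\maketitle

\section{Introduction}

An elementary embedding usually leaves a combinatorial trace, a statement which mentions no embeddings and makes sense at small cardinals as well. One then asks whether the trace can be brought down to the $\aleph_n$'s. This paper deals with that question for the rank-into-rank axioms. Recall that I3 asserts the existence of a non-trivial elementary embedding $\jmath:V_\lambda\to V_\lambda$, where $\lambda$ is the supremum of the critical sequence $\langle\jmath^n(\kappa):n\in\omega\rangle$. The axiom I2 asks for an elementary $\jmath:V\to N$ with $V_\lambda\subseteq N$.

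The set $\jmath``\lambda$ has size $\lambda$ and is far from being all of $\lambda$, so the natural trace is a J\'onsson property. Erd\H{o}s and Hajnal \cite{EH} showed that one cannot hope for too much. Every infinite cardinal $\mu$ carries a function $f:[\mu]^{\aleph_0}\to\mu$ such that $f``[A]^{\aleph_0}=\mu$ for every $A\in[\mu]^\mu$. Magidor noticed that the situation changes when only bounded sets are colored (see \cite[Question 24.1]{Ka}), and Garti and Hayut \cite{GH} named the resulting notion after him.

\begin{definition}
\label{magidor} Magidor cardinals. \newline
A cardinal $\lambda$ of countable cofinality is Magidor iff for every function $c:[\lambda]^{\aleph_0\text{-bd}}\to\lambda$ there is $A\in[\lambda]^\lambda$ such that $c``[A]^{\aleph_0\text{-bd}}\neq\lambda$. Here $[A]^{\aleph_0\text{-bd}}$ is the family of countably infinite subsets of $A$ which are bounded in $\lambda$.
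\end{definition}

The cardinal $\lambda$ of I2 is Magidor, and the first problem listed in \cite{GH} is whether $\aleph_\omega$ can be Magidor. Further work on these cardinals appears in \cite{GHS}, \cite{GH2} and, without choice, in \cite{BG}. Suppose that we also want the set $A$ to be as large as possible below each $\aleph_n$. Gluing together the functions of Erd\H{o}s and Hajnal, we get a single coloring which takes all the colors below $\aleph_n$ on $A$ whenever $n>0$ and $|A\cap\aleph_n|=\aleph_n$. So the best one can ask for is $|A\cap\aleph_{n+1}|=\aleph_n$. This is exactly how $\jmath``\lambda$ behaves along the critical sequence, and it leads to a familiar family of principles.

\begin{definition}
\label{cc} Chang's conjectures. \newline
Let $n\leq\omega$. The principle $\CC_n$ says that for every $F:\aleph_n^{<\omega}\to\aleph_n$ there is a set $X\subseteq\aleph_n$, closed under $F$, such that $|X\cap\aleph_{k+1}|=\aleph_k$ for every $k<n$.
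\end{definition}

For finite $n$ this is $(\aleph_n,\ldots,\aleph_1)\twoheadrightarrow(\aleph_{n-1},\ldots,\aleph_0)$. Thus $\CC_2$ is the classical conjecture of Chang. Silver proved its consistency, and Kunen \cite{Ku} gave another proof by collapsing a huge cardinal. Foreman \cite{F82} extended Kunen's method and obtained $\CC_3$ from a $2$-huge cardinal. The method has not been pushed any further, because of a difficulty which Foreman calls ghost coordinates \cite[p.~1040]{F10}. Eskew and Shioya \cite{ES} simplified the construction for $\CC_3$, explained this difficulty, and recorded the consistency of $\CC_4$ as open.

The principle $\CC_\omega$ is the infinite Chang conjecture. It implies every $\CC_n$, and it implies that $\aleph_\omega$ is Rowbottom. Eskew \cite{Es} identified it as the strongest member of a natural family of forms of the J\'onsson property at $\aleph_\omega$. Namely, it implies that for every strictly increasing $f:\omega\to\omega$ with $f(0)=0$, every algebra on $\aleph_\omega$ has a subalgebra $X$ with $\otp(X\cap\aleph_{f(n)})=\aleph_n$ for all $n$. Our main result is the following:

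\begin{theorem}
\label{main} The infinite Chang conjecture. \newline
Assume GCH, and let $\kappa$ be the critical point of an I2 embedding. Then there is a set generic extension in which $\kappa=\aleph_\omega$, GCH holds below $\aleph_\omega$, and $\CC_\omega$ holds.
\end{theorem}

One can force GCH while preserving I2, by a theorem of Friedman (\cite{Fr}, see also \cite{BF}, where the critical point is called $\omega$-superstrong). Hence the consistency of I2 implies that of $\CC_\omega$. For each $\CC_n$ with $n$ finite, I3 is enough (Corollary \ref{finite}). The sharp form of Magidority is derived in Section 2.

Kunen's method makes the critical sequence of an embedding into consecutive cardinals, and then lifts that embedding. We do not do this. We keep the critical point $\kappa$ of an embedding $e$ large, and we prove Chang's conjecture for finitely many successors of $\kappa$. The witness is the hull of the range of $e$ together with one more element. To lengthen the conjecture by one cardinal we collapse an interval which contains $e(\kappa)$. This destroys $e$, but we arrange that $e\circ e$ survives and has a hull of the same kind, so the step can be repeated. This is done in Section 3. In Section 4 we pass to the limit by a forcing of Prikry type.

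Several of our tools are well known. Ranges of embeddings were used to obtain instances of Chang's conjecture above a large cardinal by Hayut \cite{Ha} and by Eskew and Hayut \cite{EsH}. Laver's term forcing plays a central role in \cite{ES}, as it does here. We also use Silver's master conditions, and ideas behind Woodin's fast functions and guiding generics; all of these can be found in \cite{Cu}. The forcing of Section 4 is a relative of Magidor's iteration of Prikry type forcing notions, see \cite{Gi}.

We write $p\leq q$ when $q$ is the stronger condition. A forcing is $\delta$-closed if increasing sequences of length less than $\delta$ have upper bounds. Its \emph{size} is the least cardinality of a dense subset, and when convenient we replace the forcing by such a subset. By $\Col(\delta,\eta)$ we mean the tree ${}^{<\delta}\eta$. An order preserving map $\pi$ is a projection if for every $r\geq\pi(p)$ there is $p'\geq p$ with $\pi(p')\geq r$. The \emph{term forcing} of $\dot\bB$ over $\bA$ consists of the $\bA$-names for members of $\dot\bB$, up to forced equality, with $\dot b\leq\dot b'$ iff this is forced by the empty condition. It is $\delta$-closed whenever $\dot\bB$ is forced to be so, and its product with $\bA$ projects onto $\bA\ast\dot\bB$. An Easton iteration takes direct limits at inaccessible stages and inverse limits elsewhere. We use freely the standard facts about these iterations and about lifting embeddings, as presented in \cite{Cu}. Finally, $\kappa^{+n+1}$ stands for $\kappa^{+(n+1)}$.

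\section{Chang's conjecture and Magidority}

The principle $\CC_\omega$ speaks about finite sets. With some cardinal arithmetic it applies to infinite bounded sets as well.

\begin{claim}
\label{sharp} Sharp Magidority. \newline
Assume $\CC_\omega$ and GCH below $\aleph_\omega$. Let $0<k<\omega$, and let $c$ map the bounded subsets of $\aleph_\omega$ of size less than $\aleph_k$ into $\aleph_\omega$. Then there is a set $A\subseteq\aleph_\omega$, closed under $c$, such that $|A\cap\aleph_{n+1}|=\aleph_n$ for every $n\geq k$.
\end{claim}

\pf
Fix a large regular $\chi$. By $\CC_\omega$ there is $X\prec H(\chi)$ such that $c\in X$ and $|X\cap\omega_{n+1}|=\aleph_n$ for all $n$. Observe that for any $Z\prec H(\chi)$, every proper initial segment of $Z\cap\omega_{n+1}$ has size at most $|Z\cap\omega_n|$. In particular, $\otp(X\cap\omega_{n+1})=\omega_n$ for $n>0$.

Let $Z=\{f(\beta):f\in X,\ \dom(f)=\omega_k,\ \beta<\omega_k\}$, so $X\subseteq Z\prec H(\chi)$. If $n\geq k$ then $X\cap\omega_{n+1}$ is cofinal in $Z\cap\omega_{n+1}$. Hence $|Z\cap\omega_{k+1}|=\aleph_k$, and by the above observation $|Z\cap\omega_{n+1}|=\aleph_n$ for every $n\geq k$.

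We show by induction on $n\geq k$ that each $x\subseteq Z\cap\omega_n$ of size less than $\aleph_k$ belongs to $Z$. For $n=k$ this holds since $\aleph_k^{<\aleph_k}=\aleph_k$ and $\omega_k\subseteq Z$. If $x\subseteq Z\cap\omega_{n+1}$ then $x\subseteq\eta$ for some $\eta\in Z\cap\omega_{n+1}$, and an injection from $\eta$ into $\omega_n$ which lies in $Z$ reduces the problem to the previous level. So $A=Z\cap\aleph_\omega$ is as required.
\qedref{sharp}

In the terminology of \cite{GH}, the claim shows that $\aleph_\omega$ is Magidor and even strongly Magidor in the model of Theorem \ref{main}. The case $k=1$ shows that $\aleph_2$ colors already suffice for some color to be omitted. This is optimal, since by \cite{GH} the number of colors must exceed $2^{\aleph_0}$.

We shall obtain Chang's conjecture above an uncountable cardinal, and move it down at the very end.

\begin{lemma}
\label{down} The final collapse. \newline
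Let $\mu$ be an infinite cardinal and $n\leq\omega$. Suppose that for every $F:(\mu^{+n})^{<\omega}\to\mu^{+n}$ there is $X\supseteq\mu$, closed under $F$, such that $|X\cap\mu^{+k+1}|=\mu^{+k}$ for all $k<n$. Then $\Col(\omega,\mu)$ forces $\CC_n$.
\end{lemma}

\pf
Enumerate the conditions as $\langle p_\beta:\beta<\mu\rangle$. Given a name $\dot F$, let $F'(\langle\beta\rangle^\frown x)$ be the value of $\dot F(x)$ decided by $p_\beta$, or $0$ if there is none. A set which includes $\mu$ and is closed under $F'$ is forced to be closed under $\dot F$.
\qedref{down}

\section{Chang hulls and rank-into-rank embeddings}

We shall build a long sequence of generic extensions, so it is convenient to work with countable models.

\begin{definition}
\label{pair} Rank pairs and hulls.
\begin{enumerate}
\item[$(\aleph)$] A \emph{rank pair} $(M,e)$ consists of a countable transitive model $M$ of ZFC+GCH and an elementary $e:M\to M$ with a critical point $\kappa$, such that $\langle e^l(\kappa):l\in\omega\rangle$ is cofinal in the ordinals of $M$ and $e\restriction x\in M$ for every $x\in M$.
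\item[$(\beth)$] If $I\in M$ and $a\in e(I)$ then
$$\Hull(e,a)=\{e(f)(a):f\in M,\ \dom(f)=I\}.$$
We call it a hull of $e$ of \emph{width} $|I|$.
\item[$(\gimel)$] Let $X\prec M$ and let $\bP\in X$ be a forcing notion. A condition $p\in\bP$ is \emph{totally $X$-generic} iff for every dense open $D\subseteq\bP$ in $X$ there is $p'\leq p$ with $p'\in D\cap X$.
\end{enumerate}
\end{definition}

If $\jmath:V_\lambda\to V_\lambda$ witnesses I3 and GCH holds, then $(V_\lambda,\jmath)$ is a rank pair in any extension in which $\lambda$ is countable. When a rank pair $(M,e)$ is given, $\kappa$ is its critical point, and cardinals and forcing notions are computed in $M$ unless we say otherwise.

A hull $X$ of width $|I|$ is an elementary submodel of $M$ which includes the range of $e$, and $X\cap x\in M$ for every $x\in M$. Counting functions, we see that for every infinite cardinal $\eta$,
\begin{equation}
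\label{count}
\eta\leq|X\cap e(\eta)|\leq\eta^{|I|}.
\end{equation}
The following notion is our induction hypothesis.

\begin{definition}
\label{changhull} Chang hulls. \newline
Let $(M,e)$ be a rank pair, $2\leq n<\omega$ and $\nu=\kappa^{+n}$. We say that $X$ is an \emph{$n$-Chang hull} iff:
\begin{enumerate}
\item[$(\aleph)$] $X$ is a hull of $e$ of width $\kappa^{+n-1}$, and $\kappa^{++}\subseteq X$.
\item[$(\beth)$] $|X\cap\kappa^{+k+1}|=\kappa^{+k}$ whenever $2\leq k\leq n$.
\item[$(\gimel)$] There is a totally $X$-generic condition in $\Col(\nu^+,e(\nu))$.
\end{enumerate}
\end{definition}

Requirement $(\gimel)$ cannot be met by listing dense sets. The hull contains $\nu$ conditions and $\nu^+$ dense sets, one cardinal too many. We overcome this by guessing the dense sets.

\begin{lemma}
\label{diamond} Generic sequences from diamond. \newline
Let $(M,e)$ be a rank pair, let $\nu=\kappa^{+n}$ with $n\geq1$, and let $\delta\in\{\nu^+,\nu^{++}\}$. Let $Y=\Hull(e,s)$, where $s=e``\nu$ and $I=[\nu]^{<\kappa}$. Then $H(\nu^+)\subseteq Y$, and $M$ contains an increasing sequence $\langle p_\zeta:\zeta<\nu^+\rangle$ of members of $Y\cap\Col(\delta,e(\nu^+))$ which meets every dense set in $Y$.
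\end{lemma}

\pf
The hull $Y$ is a copy of the ultrapower of $M$ by a normal fine measure on $I$, and the usual argument shows that it is closed under $\nu$-sequences which lie in $M$. In particular, $H(\nu^+)\subseteq Y$.

We work in $M$. Since $2^\nu=\nu^+$ and $\nu^\kappa=\nu$, diamond holds on the ordinals of cofinality $\kappa$ below $\nu^+$, by Gregory \cite{Gr}. After coding, we get a sequence $\langle R_\zeta:\zeta<\nu^+\rangle$ such that for every $R\subseteq I\times{}^{<\kappa}\nu^+$ there are stationarily many $\zeta$ of cofinality $\kappa$ with $R\cap(I\times{}^{<\kappa}\zeta)=R_\zeta$. Put
$$D_\zeta=\{p\in\Col(\delta,e(\nu^+)):(s,p)\in e(R_\zeta)\}\in Y.$$
Let $p_0=\emptyset$ and take unions at limit stages; these unions belong to $Y$ by its closure. If $p_\zeta$ has an extension in $D_\zeta$, let $p_{\zeta+1}$ be such an extension in $Y$. Otherwise let $p_{\zeta+1}=p_\zeta$.

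Let $D\in Y$ be dense. Write $\delta=e(x\mapsto\delta_x)(s)$ and $D=e(f)(s)$, where $\delta_x<\kappa$ and $f(x)$ is dense in $\Col(\delta_x,\nu^+)$ for every $x\in I$. Let $R=\{(x,p):p\in f(x)\}$. There is a club $C\subseteq\nu^+$ such that every $\zeta\in C$ of cofinality $\kappa$ satisfies:
\begin{enumerate}
\item[$(a)$] $f(x)\cap\Col(\delta_x,\zeta)$ is dense in $\Col(\delta_x,\zeta)$ for every $x\in I$.
\item[$(b)$] $p_\varepsilon\in\Col(\delta,e(\zeta))$ for every $\varepsilon<\zeta$.
\end{enumerate}
For $(a)$ we use $\nu^{<\kappa}=\nu$. For $(b)$, note that $p_\varepsilon$ is represented by a function from $I$ into ${}^{<\kappa}\nu^+$, and the range of this function is included in some ${}^{<\kappa}\zeta$.

Choose such a $\zeta$ at which $R$ is guessed. Then $D_\zeta=D\cap\Col(\delta,e(\zeta))$. This set is dense in $\Col(\delta,e(\zeta))$ by $(a)$, and $p_\zeta\in\Col(\delta,e(\zeta))$ by $(b)$. Hence $p_{\zeta+1}\in D$.
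\qedref{diamond}

\begin{corollary}
\label{base} The first Chang hull. \newline
Every rank pair has a $2$-Chang hull.
\end{corollary}

\pf
Apply Lemma \ref{diamond} with $\nu=\kappa^+$ and $\delta=\kappa^{+3}$. The hull $Y$ has width $\kappa^+$ and includes $\kappa^{++}$. By \eqref{count}, $|Y\cap\kappa^{+3}|\leq|Y\cap e(\kappa)|\leq\kappa^{++}$. The union of the $p_\zeta$'s is a totally $Y$-generic condition in $\Col(\kappa^{+3},e(\kappa^{++}))$.
\qedref{base}

We plan to collapse $e(\nu)$ to $\nu^+$, so that $e(\nu^+)$ becomes $\nu^{++}$. The next lemma prepares the generic condition that will be needed after this collapse.

\begin{lemma}
\label{square} Squaring the embedding. \newline
Let $X$ be an $n$-Chang hull of $(M,e)$, let $\nu=\kappa^{+n}$ and let $d=e\circ e$. Then there is a hull $X'$ of $d$ of width $\nu$ such that:
\begin{enumerate}
\item[$(a)$] $X'\cap H(e(\nu^+))=X\cap H(e(\nu^+))$.
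\item[$(b)$] Each of $\Col(\nu^+,e(\nu))$ and $\Col(e(\nu^+),d(\nu^+))$ has a totally $X'$-generic condition.
\end{enumerate}
\end{lemma}

\pf
Write $X=\Hull(e,a)$ with $a\in e(J)$, where $J=\kappa^{+n-1}$. Let $Y,s$ and $\langle p_\zeta:\zeta<\nu^+\rangle$ be given by Lemma \ref{diamond} for $\nu$ and $\delta=\nu^+$. Define
$$X'=\{e(f)(a):f\in Y,\ \dom(f)=J\}\subseteq X.$$
The functions in $Y$ with domain $J$ are those of the form $\beta\mapsto e(F)(s,\beta)$, where $F\in M$ has domain $[\nu]^{<\kappa}\times\kappa$. For such a function $f$ we have $e(f)(a)=d(F)(e(s),a)$. So $X'=\Hull(d,(e(s),a))$, and its width is $\nu$.

Every member of $X\cap H(e(\nu^+))$ is $e(f)(a)$ for some $f\in H(\nu^+)\subseteq Y$. This proves $(a)$. All subsets of $\Col(\nu^+,e(\nu))$ belong to $H(e(\nu^+))$, so a totally $X$-generic condition in this forcing is totally $X'$-generic.

Finally, $p=\bigcup_{\zeta<\nu^+}e(p_\zeta)$ is a condition in $\Col(e(\nu^+),d(\nu^+))$. Let $D\in X'$ be a dense open subset of this forcing. We can write $D=e(f)(a)$, where $f\in Y$ and each $f(\beta)$ is dense open in $\Col(\nu^+,e(\nu^+))$. The set $\bigcap_{\beta\in J}f(\beta)$ is dense and belongs to $Y$, so it contains some $p_\zeta$. Then $e(p_\zeta)\in D\cap X'$ and $e(p_\zeta)\leq p$.
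\qedref{square}

Totally generic conditions pass from collapses to other closed forcing notions.

\begin{lemma}
\label{absorb} Absorption and products. \newline
Let $X\prec M$, and assume that $\delta,\eta,\bA,\bB\in X$.
\begin{enumerate}
\item[$(a)$] Suppose that $\bB$ is $\delta$-closed, $|\bB|\leq\eta$, and $\Col(\delta,\eta)$ has a totally $X$-generic condition. Then every $b\in\bB\cap X$ has a totally $X$-generic extension.
\item[$(b)$] Suppose that $\bB$ is $|\bA|^+$-closed and $b^*\in\bB$ is totally $X$-generic. Then for every dense open $D\subseteq\bA\times\bB$ in $X$ there is $b\leq b^*$ in $X$ such that $\{a:(a,b)\in D\}$ is dense in $\bA$. In particular, if $a^*\in\bA$ is totally $X$-generic then so is $(a^*,b^*)$.
\end{enumerate}
\end{lemma}

\pf
For $(a)$, define $\pi:\Col(\delta,\eta)\to\bB$ by recursion on length. Let $\pi(\emptyset)=b$, let $\langle\pi(p^\frown\langle\beta\rangle):\beta<\eta\rangle$ list the extensions of $\pi(p)$, and take upper bounds at limits. This is a projection, and we may choose it in $X$. It sends a totally $X$-generic condition to a totally $X$-generic condition. For $(b)$, the set of those $b$ for which $\{a:(a,b)\in D\}$ is dense belongs to $X$, and it is dense open by the closure of $\bB$.
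\qedref{absorb}

In order to lift $d$ we need a preparation of length $\kappa$ whose image under $d$ collapses $e(\nu)$ at stage $\kappa$. No function $f:\kappa\to\kappa$ in $M$ can guide such a preparation, because $d(f)(\kappa)=e(f)(\kappa)<e(\kappa)$. So we first add a new function.

\begin{definition}
\label{layer} Layers. \newline
Assume GCH. Let $\theta$ be inaccessible and $2\leq n<\omega$. The \emph{layer} $\bS_n(\theta)$ is $\bK_{\theta+1}\ast\dot\bL_\theta$, where:
\begin{enumerate}
\item[$(\aleph)$] $\bK_{\theta+1}$ is the Easton iteration which forces with ${}^{<\alpha}\alpha$ at every inaccessible $\alpha\leq\theta$, thus adding a function $f_\alpha:\alpha\to\alpha$.
\item[$(\beth)$] $\bL_\theta$ is an Easton iteration of length $\theta$. If $\alpha$ is inaccessible and closed under $f_\theta$, and $f_\theta(\alpha)$ is an inaccessible above $\alpha$, then stage $\alpha$ is $\Col(\alpha^{+n+1},f_\theta(\alpha)^{+n})$. All other stages are trivial.
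\end{enumerate}
\end{definition}

The layer $\bS_n(\theta)$ has size $\theta$, it is determined by $V_\theta$, and it preserves GCH and the inaccessibility of $\theta$.

For inaccessibles $\xi<\sigma<\theta$, let $c_{\xi,\sigma}\in\bS_n(\theta)$ be the condition which says that $f_\theta$ extends $f_\xi{}^\frown\langle\sigma\rangle$. Above $c_{\xi,\sigma}$ the layer decomposes as
\begin{equation}
\label{six}
\bK_{\xi+1}\ast\bK_{(\xi,\sigma]}\ast\bK_{(\sigma,\theta]}\ast\bL_\xi\ast\bC\ast\bL_{(\xi,\theta)},
\end{equation}
where $\bC=\Col(\xi^{+n+1},\sigma^{+n})$ and the third factor is taken above $c_{\xi,\sigma}$. The second factor is closed up to the first inaccessible above $\xi$. The third and the sixth are closed up to the first inaccessible above $\sigma$. Hence $\bL_\xi\ast\bC$ is already computed correctly in the extension by $\bK_{\xi+1}$, and the first and fourth factors together form $\bS_n(\xi)$. If $G\subseteq\bS_n(\theta)$ is generic and contains $c_{\xi,\sigma}$, we write $G\restriction\xi$ for the induced generic subset of $\bS_n(\xi)$.

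Let $\bT^-$ be the product of the term forcing of the second factor over $\bK_{\xi+1}$ and the term forcing of $\bC$ over $\bS_n(\xi)$. Let $\bT^+$ be the product of the term forcings of the third and the sixth factors, each over everything to its left in \eqref{six}. Set
$$\bT^n_{\xi,\sigma}(\theta)=\bT^-\times\bT^+.$$
Its members are called \emph{pure} conditions, and we regard them also as members of $\bS_n(\theta)$ above $c_{\xi,\sigma}$. If $w\in\bS_n(\xi)$ and $t$ is pure, then $w\vee t$ is the condition whose six coordinates are supplied by $w$ and $t$.

\begin{claim}
\label{factor} Properties of layers.
\begin{enumerate}
\item[$(a)$] $\bT^-$ is $\xi^{+n+1}$-closed and $|\bT^-|\leq\sigma^{+n}$, while $\bT^+$ is $\sigma^{+n+1}$-closed and $|\bT^+|\leq\theta^+$.
\item[$(b)$] The map $(w,t)\mapsto w\vee t$ is a projection from $\bS_n(\xi)\times\bT^n_{\xi,\sigma}(\theta)$ to the part of $\bS_n(\theta)$ above $c_{\xi,\sigma}$.
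\item[$(c)$] Let $G$ be generic with $c_{\xi,\sigma}\in G$. Then every $\xi^{+n}$-sequence of ordinals in $V[G]$ lies in $V[G\restriction\xi]$. The cardinals $\xi,\ldots,\xi^{+n+1}$ are preserved, and the next cardinal is $(\sigma^{+n+1})^V$.
\item[$(d)$] Let $i:V\to N$ be elementary with critical point $\xi$, and let $G$ be $N$-generic for $i(\bS_n(\xi))$ and contain some $c_{\xi,\sigma}$. Then $i$ lifts to $i:V[G\restriction\xi]\to N[G]$, with $i(G\restriction\xi)=G$.
\end{enumerate}
\end{claim}

\pf
Part $(a)$ follows from the closure of the factors and from GCH. For $(b)$, let $x\geq w\vee t$. By strengthening the first three coordinates of $x$, we may assume that its fourth and fifth coordinates are names over $\bK_{\xi+1}$ and $\bS_n(\xi)$ respectively. Replace each coordinate of $x$ by the name which equals it when it extends the corresponding coordinate of $w\vee t$, and equals the latter otherwise. The result is equivalent to $x$, and it has the form $w'\vee t'$ with $(w',t')\geq(w,t)$.

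For $(c)$, the last two factors of \eqref{six} add no $\xi^{+n}$-sequences, and an $\bL_\xi$-name for such a sequence is not added by the second and third factors. The first four factors preserve the cardinals above $\xi$, the fifth collapses $\sigma^{+n}$ and has size $\sigma^{+n}$, and the sixth preserves $\sigma^{+n+1}$ by its closure.

For $(d)$, the filter $G\restriction\xi$ is $V$-generic since $V_{\xi+1}\subseteq N$. We lift first through $\bK_\xi$, whose conditions are fixed by $i$. Then we lift through $f_\xi$, using $f_\xi\subseteq f_{i(\xi)}$. Finally we lift through $\bL_\xi$, whose conditions are again fixed.
\qedref{factor}

For a rank pair, a lifting through the first step of an Easton iteration can be continued along the whole critical sequence. The argument is familiar, see for instance \cite{Co}.

\begin{lemma}
\label{lift} Lifting a rank pair. \newline
Let $(M,d)$ be a rank pair, and let $\bA\in M$ be a forcing of size $\kappa$ which preserves GCH and the inaccessibility of $\kappa$. Assume that $d(\bA)=\bA\ast\dot\bR$, where $\dot\bR$ is forced to be $\kappa^+$-directed closed. Let $G_1=G_0\ast R_0$ be $M$-generic for $d(\bA)$, with $d``G_0\subseteq G_1$.

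Then there is a rank pair $(M',d')$ such that $d'\supseteq d$, $d'(G_0)=G_1$, and $M'\supseteq M[G_1]$ has the same ordinals and the same $d(\kappa)$-sequences of ordinals as $M[G_1]$.
\end{lemma}

\pf
Let $\kappa_l=d^l(\kappa)$. We choose generic filters $G_{l+1}=G_l\ast R_l$ for $d^{l+1}(\bA)=d^l(\bA)\ast d^l(\dot\bR)$ such that $d$ lifts to a map from $M[G_l]$ to $M[G_{l+1}]$. Suppose that $G_{l+1}$ has been chosen. The set $d``R_l$ belongs to $M[G_{l+1}]$, it is directed, and it has a cofinal subset of cardinality at most $\kappa_{l+1}$. The forcing named by $d^{l+1}(\dot\bR)$ is $\kappa_{l+1}^+$-directed closed, so we can choose $R_{l+1}\supseteq d``R_l$.

Let $M'=\bigcup_lM[G_l]$ and let $d'$ be the union of the liftings. The models $M'$ and $M[G_l]$ have the same $\kappa_l$-sequences of ordinals, and hence the same $V_{\kappa_l}$. The map $d'$ embeds $V_{\kappa_l}^{M'}$ elementarily in $V_{\kappa_{l+1}}^{M'}$, and for $l=0$ it is the identity. So $V_{\kappa_0}^{M'}\prec V_{\kappa_1}^{M'}$, and by applying $d'$ repeatedly we see that these structures form an elementary chain. Therefore $M'$ satisfies ZFC+GCH and $d':M'\to M'$ is elementary. Finally, $d'\restriction x\in M[G_{l+1}]$ whenever $x\in M[G_l]$.
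\qedref{lift}

We come to the main theorem of this section. The function $q$ in its statement will be needed only in the next section.

\begin{theorem}
\label{step} Adding one cardinal. \newline
Let $X$ be an $n$-Chang hull of $(M,e)$, and let $S$ be $M$-generic for $\bS_n(\kappa)$. Let $q\in M$ be a function such that $q(\xi,\sigma)\in\bT^n_{\xi,\sigma}(\kappa)$ for all inaccessible $\xi<\sigma<\kappa$. Then there is a rank pair $(M',e')$ with an $(n+1)$-Chang hull $X^*$ such that:
\begin{enumerate}
\item[$(a)$] $M'\supseteq M[S]$ has the same ordinals and the same $\kappa^{+n}$-sequences of ordinals as $M[S]$, and $e'\restriction M=e\circ e$.
\item[$(b)$] $X^*\cap\kappa^{+n+1}=X\cap\kappa^{+n+1}$, and $(\kappa^{+n+2})^{M'}=e(\kappa^{+n+1})$.
\item[$(c)$] $e'(q)(\kappa,e(\kappa))\in e'(S)$, and $e'(S)\restriction\kappa=S$.
\end{enumerate}
\end{theorem}

\pf
Let $\nu=\kappa^{+n}$, $d=e\circ e$, $\sigma=e(\kappa)$ and $\theta=d(\kappa)$. Let $X'=\Hull(d,b)$ be given by Lemma \ref{square}, with $b\in d(\nu)$. Notice that $\kappa,\sigma,\theta\in X'$ and $\bS_n(\kappa)\subseteq H(\kappa^+)\subseteq X'$.

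\medskip\noindent\emph{A generic condition.}
Let $\bS^c$ be the part of $\bS_n(\theta)$ above $c_{\kappa,\sigma}$, and let $\bT=\bT^-\times\bT^+$ be $\bT^n_{\kappa,\sigma}(\theta)$. Let $\dot\bB$ be an $\bS^c$-name for $\Col(e(\nu^+),d(\nu^+))$, and let $\bT^{\bB}$ be its term forcing. By Claim \ref{factor}, $\bT^-$ is $\nu^+$-closed and has cardinality at most $e(\nu)$. Likewise, $\bT^+\times\bT^{\bB}$ is $e(\nu^+)$-closed and has cardinality $d(\nu^+)$. By Lemmas \ref{square} and \ref{absorb} there is a totally $X'$-generic condition $(t^*,\dot y^*)\in\bT\times\bT^{\bB}$ with $t^*\geq d(q)(\kappa,\sigma)$.

The product $\bS_n(\kappa)\times(\bT\times\bT^{\bB})$ projects to $\bS^c\ast\dot\bB$. So Lemma \ref{absorb}$(b)$ and the genericity of $S$ give:
\begin{enumerate}
\item[$(\ast)$] For every dense open $D\subseteq\bS^c\ast\dot\bB$ in $X'$ there are $w\in S$ and $(t,\dot y)\leq(t^*,\dot y^*)$ such that $(w\vee t,\dot y)\in D\cap X'$.
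\end{enumerate}

Choose an $M[S]$-generic subset of $\bT$ which contains $t^*$, and project its product with $S$. We get an $M$-generic $G=K\ast L\subseteq\bS_n(\theta)$ with $t^*\in G$ and $G\restriction\kappa=S$. Let $\bB$ and $y^*$ be the interpretations of $\dot\bB$ and $\dot y^*$. By $(\ast)$, the models $X'[G]$ and $X'$ have the same ordinals, and $y^*$ is totally $X'[G]$-generic.

\medskip\noindent\emph{The new rank pair.}
Write $L=L_\kappa\ast g\ast L'$, where $g$ is generic for $\bC=\Col(\nu^+,e(\nu))$. Apply Lemma \ref{lift} to $(M,d)$ with $\bA=\bK_{\kappa+1}$ and $G_1=K$, and let $M^K$ be the resulting model. It has the same $\theta$-sequences of ordinals as $M[K]$, so $L$ is generic over $M^K$. Apply Lemma \ref{lift} again, over $M^K$, with $\bA=\bL_\kappa$ and $G_1=L$. In both cases $d``G_0\subseteq G_1$, as in the proof of Claim \ref{factor}$(d)$. Let $(M',e')$ be the result, so $e'(S)=G$.

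Put $M_1=M^K[L_\kappa]$. From the closure of the factors in \eqref{six} and from Lemma \ref{lift}, sequences of ordinals are located as follows:
\begin{enumerate}
\item[$(\alpha)$] The $\theta$-sequences in $M'$ lie in $M[G]$.
\item[$(\beta)$] The $\nu^+$-sequences in $M'$ lie in $M_1[g]$.
\item[$(\gamma)$] The $\nu$-sequences in $M'$ and the $\nu^+$-sequences in $M_1$ lie in $M[S]$.
\end{enumerate}
This gives $(a)$ and $(c)$, and also $(\nu^{++})^{M'}=e(\nu^+)$.

Let $X^*=\Hull(e',b)$, a hull of width $\nu$. The members of $X^*$ which are represented by functions from $M[S]$ are exactly the members of $X'[G]$. By $(\gamma)$, the hull $X^*$ has the same ordinals as $X'[G]$, and hence as $X'$. So $X^*\cap e(\nu^+)=X\cap e(\nu^+)$, and by \eqref{count} this set has size $\nu^+$. We have proved $(b)$, as well as $(\aleph)$ and $(\beth)$ of Definition \ref{changhull} for $n+1$.

\medskip\noindent\emph{Requirement $(\gimel)$.}
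By $(\alpha)$, the forcing $\bB$ is $\Col(\nu^{++},e'(\nu^+))$ as computed in $M'$. It remains to show that $y^*$ is totally $X^*$-generic. The difficulty is that $X^*$ has dense sets which are not in $X'[G]$.

Write $\bB=e'(\langle\bB_\beta:\beta<\nu\rangle)(b)$, where the sequence belongs to $M[S]$ and each $\bB_\beta$ is $\Col(\delta_\beta,\nu^+)$ for some $\delta_\beta<\kappa$. In particular, $|\bB_\beta|\leq\nu^+$. Let
$$\Gamma=\Big\{u\in\prod_{\beta<\nu}\bB_\beta:e'(u)(b)\leq y^*\Big\}.$$
We claim that $\Gamma\in M[S]$. By $(\gamma)$, each $u$ in the product has an $\bS_n(\kappa)$-name $\dot u\in M$. Apply $(\ast)$ to the set of pairs $(x,\dot y)$ such that either $x$ forces $d(\dot u)(b)\leq\dot y$, or $x$ forces that no extension of $\dot y$ extends $d(\dot u)(b)$. We see that $u\in\Gamma$ iff $w\vee t^*\Vdash d(\dot u)(b)\leq\dot y^*$ for some $w\in S$. This proves the claim, since the restriction of $d$ to the relevant set of names belongs to $M$.

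Let $D\in X^*$ be dense in $\bB$. Write $D=e'(f)(b)$, where $f(\beta)$ is dense in $\bB_\beta$ for every $\beta<\nu$. By $(\beta)$, $f$ has a $\bC$-name $\dot f\in M_1$, and we may assume that $\dot f$ is forced to be a sequence of dense sets. Working in $M_1$, we show that the following set is dense in $\bC$:
$$\Delta=\{p\in\bC:\exists u\in\Gamma\ \forall\beta<\nu\ \ p\Vdash u(\beta)\in\dot f(\beta)\}.$$
Given $p\in\bC$, use the $\nu^+$-closure of $\bC$ to build an increasing sequence $\langle p_\zeta:\zeta<\nu^+\rangle$ above $p$ such that for every $\beta<\nu$ the set
$$E(\beta)=\{y\in\bB_\beta:\exists\zeta<\nu^+\ \ p_\zeta\Vdash y\in\dot f(\beta)\}$$
is dense in $\bB_\beta$. This involves only $\nu^+$ tasks. By $(\gamma)$ we have $E\in M[S]$, so $e'(E)(b)$ is a dense subset of $\bB$ which belongs to $X'[G]$. As $y^*$ is totally $X'[G]$-generic, there is $u\in\Gamma$ with $e'(u)(b)\in e'(E)(b)$. Changing $u$ at the places where $u(\beta)\notin E(\beta)$ does not change $e'(u)(b)$, so we may assume that $u(\beta)\in E(\beta)$ for all $\beta<\nu$. Since $\nu^+$ is regular, a single $p_\zeta$ witnesses all these memberships, and $p_\zeta\in\Delta$.

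The filter $g$ is generic over $M_1$, so it meets $\Delta$. Hence there is $u\in\Gamma$ with $u(\beta)\in f(\beta)$ for all $\beta$. Then $e'(u)(b)\in D\cap X^*$ and $e'(u)(b)\leq y^*$.
\qedref{step}

\begin{corollary}
\label{finite} Chang's conjecture of finite length. \newline
If I3 is consistent then so is ${\rm GCH}+\CC_n$, for every $n\in\omega$. In particular, this holds for $(\aleph_4,\aleph_3,\aleph_2,\aleph_1)\twoheadrightarrow(\aleph_3,\aleph_2,\aleph_1,\aleph_0)$.
\end{corollary}

\pf
We may assume I3 together with GCH, see \cite{Co} or \cite{Di}. After collapsing $\lambda$ we have a rank pair. Corollary \ref{base} and Theorem \ref{step} yield, for any $n>0$, a rank pair $(M,e)$ with an $(n+1)$-Chang hull $X$. The hypothesis of Lemma \ref{down} holds in $M$ for $\mu=\kappa^{++}$. Indeed, otherwise $X$ would contain a counterexample $F$, but $X\cap\kappa^{+n+2}\in M$ is closed under $F$. Now force over $M$ with $\Col(\omega,\mu)$.
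\qedref{finite}

\section{Prikry forcing and the infinite Chang conjecture}

In this section we assume GCH, and we fix an embedding $\jmath:V\to N$ with critical point $\kappa$ such that $V_\lambda\subseteq N$, where $\lambda=\sup_l\jmath^l(\kappa)$. Let $U=\{A\subseteq\kappa:\kappa\in\jmath(A)\}$.

Repeating Theorem \ref{step} gives a set which has the right size at infinitely many consecutive cardinals. However, there is no model of ZFC at the limit, and no reason for this set to be closed under a given function. So we imitate the construction by a forcing of Prikry type, in which some $\xi<\kappa$ plays the role of $\kappa$ and $\kappa$ plays the role of $\lambda$. If Chang's conjecture failed there, we would get a well-founded relation on $V_\kappa$. The hulls of Section 3 will show that the corresponding relation on $V_\lambda$ is ill-founded.

Let $(M,e)$ be a rank pair, or the pair $(V_\lambda,\jmath\restriction V_\lambda)$. For $A\in M$ with $A\subseteq V_\kappa^M$, the \emph{stretch} of $A$ is $A^\infty=\bigcup_le^l(A)$. By the elementary chain argument of Lemma \ref{lift},
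\begin{equation}
\label{stretch}
(V_\kappa^M,\in,A_0,\ldots,A_k)\prec(M,\in,A_0^\infty,\ldots,A_k^\infty).
\end{equation}
The next lemma is a form of the iterability of I2 embeddings. It is the only place where we use more than I3.

\begin{lemma}
\label{wf} Stretching well-founded relations. \newline
If $R$ is a well-founded relation on $V_\kappa$, then its stretch $R^\infty$ by $\jmath$ is well-founded.
\end{lemma}

\pf
Let $I$ be the ill-founded part of $R^\infty$. We have $\jmath(R^\infty)=R^\infty$, and the ill-founded part is absolute between $V$ and $N$, so $\jmath(I)=I$. Hence $I=(I\cap V_\kappa)^\infty$. If $I\neq\emptyset$ then by \eqref{stretch} the set $I\cap V_\kappa$ is non-empty and has no $R$-minimal member.
\qedref{wf}

Let $\bS_{<2}$ be the trivial forcing, and let $\bS_{<n+1}=\bS_{<n}\ast\dot\bS_n(\kappa)$. Each $\bS_{<n}$ has size at most $\kappa$. A generic filter for it is written $S_{<n}=S_2\ast\cdots\ast S_{n-1}$, and $\bS_{[n,m)}$ denotes the quotient $\bS_{<m}/S_{<n}$.

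For $\xi<\kappa$ let $\bQ^\xi$ consist of the sequences $\langle\dot p_n:2\leq n<\omega\rangle$ such that $\dot p_n$ is an $\bS_{<n}$-name for a function which assigns a pure condition $p_n(\sigma)\in\bT^n_{\xi,\sigma}(\kappa)$ to each inaccessible $\sigma\in(\xi,\kappa)$. If $\xi$ is not inaccessible in the extension then this function is empty. One sequence extends another if this is forced to hold for every $n$ and $\sigma$. Thus $\bQ^\xi$ is $|\xi|^+$-closed.

Let $\bQ$ be the set of sequences $q=\langle q^\xi:\xi<\kappa\rangle$ with $q^\xi\in\bQ^\xi$, where $q\leq\bar q$ iff $q^\xi\leq\bar q^{\,\xi}$ for all sufficiently large $\xi$. The usual diagonalization shows that $\bQ$ is $\kappa^+$-closed. In $V[S_{<n}]$ we write $q_n(\xi,\sigma)$ for the value at $\sigma$ of the $n$-th coordinate of $q^\xi$.

For $q\in\bQ$ we define in $V[S_{<n}]$ a family $\cF_n(q)$ of subsets of $\kappa$. Let $\cF_2(q)=U$. Let $\cF_{n+1}(q)$ consist of the sets which include
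$$B_n(A,q)=\{\xi\in A:\exists\sigma\in A\ \ q_n(\xi,\sigma)\in S_n\}$$
for some $A\in\cF_n(q)$. By induction on $n$, these families are closed under removing bounded sets, and $q\leq\bar q$ implies $\cF_n(q)\subseteq\cF_n(\bar q)$.

\begin{claim}
\label{measures} The measures. \newline
Let $\cG\times S_{<n}$ be generic for $\bQ\times\bS_{<n}$. Then $U_n=\bigcup_{q\in\cG}\cF_n(q)$ is a normal measure on $\kappa$ in $V[\cG,S_{<n}]$.
\end{claim}

\pf
Since $\bQ$ is $\kappa^+$-closed and $\bS_{<n}$ has size at most $\kappa$, the model $V[S_{<n}]$ is closed under $\kappa$-sequences in $V[\cG,S_{<n}]$. In particular the claim holds for $n=2$. Assume it for $n$, and let $i:V[S_{<n}]\to N'$ be the ultrapower by $U_n\times U_n$. The two coordinate functions represent $\kappa$ and an ordinal $\kappa'$.

The conditions $i(q_n)(\kappa,\kappa')$ for $q\in\cG$ generate an $N'$-generic filter on $\bT^n_{\kappa,\kappa'}(i(\kappa))$, as computed in $N'$. Indeed, a dense open set in $N'$ is represented by a family of dense open sets $D_{\xi,\sigma}\subseteq\bT^n_{\xi,\sigma}(\kappa)$. Given a name for such a family, for densely many $q\in\bQ$ it is forced that $q_n(\xi,\sigma)\in D_{\xi,\sigma}$ for all $\xi$ and $\sigma$.

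Let $S_n$ be generic over $V[\cG,S_{<n}]$. By Claim \ref{factor}, the filter above and $S_n$ give an $N'$-generic subset of $i(\bS_n(\kappa))$, and $i$ lifts to $V[S_{<n+1}]$. So $U'=\{Y\subseteq\kappa:\kappa\in i(Y)\}$ is a normal measure in $V[\cG,S_{<n+1}]$. It contains $B_n(A,q)$ whenever $A\in U_n$ and $q\in\cG$, hence $U_{n+1}\subseteq U'$.

Conversely, let $Y\in U'$ and let $\dot Y\in V[S_{<n}]$ be a name for it. There are $w\in S_n$ and $q\in\cG$ such that $w\vee i(q_n)(\kappa,\kappa')$ forces $\kappa\in i(\dot Y)$. By Claim \ref{factor}$(d)$, the same is forced by $i(w)$ together with $i(q_n)(\kappa,\kappa')$. By \L o\'s's theorem and the normality of $U_n$, there is $A\in U_n$ such that for all $\xi<\sigma$ in $A$, the conditions $w$ and $q_n(\xi,\sigma)$ together force $\xi\in\dot Y$. So $B_n(A,q)\subseteq Y$. After extending $q$ within $\cG$ and removing a bounded set from $A$ we have also $A\in\cF_n(q)$, and therefore $Y\in U_{n+1}$.
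\qedref{measures}

We now work over $V[\cG]$, and we fix an inaccessible $\xi<\kappa$. A \emph{$\xi$-path} is a generic $S_{<n}$ such that each $S_k$ contains some $c_{\xi,\sigma}$. Statements about all paths are to be read as statements about forcing. Given a $\xi$-path $S_{<n}$ and $k\leq n+1$, let $\mu_k$ be $\xi^{+k}$ as computed in $V[\cG,S_{<n}]$. By Claim \ref{factor}$(c)$, the cardinal $\xi$ is still inaccessible there, $\mu_k$ does not change when the path is extended, and $\mu_{n+2}>\sigma$ if $c_{\xi,\sigma}\in S_n$.

\begin{definition}
\label{prikry} Tails and the forcing $\bP^\xi$.
\begin{enumerate}
\item[$(\aleph)$] Let $S_{<n}$ be a $\xi$-path. An \emph{$n$-tail} is a sequence $\vec p=\langle(\dot A_k,\dot p_k):n\leq k<\omega\rangle\in V[\cG,S_{<n}]$, where $\dot A_k$ is an $\bS_{[n,k)}$-name for a member of $U_k$, and $\dot p_k$ is an $\bS_{[n,k)}$-name for a function as in the definition of $\bQ^\xi$. We let $\vec p\leq\vec p\,'$ iff it is forced that $A'_k\subseteq A_k$ and $p_k(\sigma)\leq p'_k(\sigma)$ for all $k$ and $\sigma$.
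\item[$(\beth)$] An extension $S_{<m}$ of $S_{<n}$ \emph{obeys} $\vec p$ iff for every $k\in[n,m)$ there is $\sigma\in A_k$ with $p_k(\sigma)\in S_k$. The $m$-tail obtained from $\vec p$ by dropping the coordinates below $m$ and partially interpreting the remaining names is denoted by $\vec p/S_{<m}$.
\item[$(\gimel)$] A condition in $\bP^\xi$ is a triple $(n,r,\vec p)$, where $r\in\bS_{<n}$ forces that the generic filter is a $\xi$-path, and $\vec p$ is a name for an $n$-tail. We let $(n,r,\vec p)\leq(m,r',\vec p\,')$ iff $n\leq m$, $r\leq r'\restriction n$, and $r'$ forces that $S_{<m}$ obeys $\vec p$ and that $\vec p/S_{<m}\leq\vec p\,'$.
\end{enumerate}
\end{definition}

The order on $n$-tails is $\mu_{n+1}$-closed, by Claim \ref{factor}$(a)$ and the completeness of the measures. A generic subset of $\bP^\xi$ gives a sequence $\langle S_k:2\leq k<\omega\rangle$ whose initial segments are $\xi$-paths, and by density $\sup_k\mu_k=\kappa$.

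Tails say nothing about the parts of the layers below $\xi$, and we keep track of these parts separately. Given a $\xi$-path $S_{<n}$, let $\bW^\xi_n$ be the finite support iteration $\bS_n(\xi)\ast\dot\bS_{n+1}(\xi)\ast\cdots$, computed in $V[\cG,S_{<n}]$. Its size is $\xi$. If $S_{<m}$ is a longer $\xi$-path then by Claim \ref{factor}$(c)$ the filter $(S_n\restriction\xi)\ast\cdots\ast(S_{m-1}\restriction\xi)$ is generic for the part of $\bW^\xi_n$ below $m$. We say that $S_{<m}$ \emph{realizes} $w\in\bW_n^\xi$ iff $w$ is supported below $m$ and belongs to this filter.

By Claim \ref{factor}$(b)$, for every $w$ and every $n$-tail $\vec p$ there is a path which realizes $w$ and obeys $\vec p$. Applying this to longer paths as well, a density argument shows that $\bP^\xi$ forces $\langle S_k\restriction\xi:k\geq n\rangle$ to be $\bW^\xi_n$-generic over $V[\cG,S_{<n}]$.

Let $D\subseteq\bP^\xi$ be open, and work in $V[\cG,S_{<n}]$. An $n$-tail \emph{lies in} $D$ iff it is the interpretation of $\vec p$ for some $(n,r,\vec p)\in D$ with $r\in S_{<n}$. Since $D$ is open, any name for the tail can be used here. A pair $(w,\vec p)$, where $w\in\bW_n^\xi$ is supported below $m$ and $\vec p$ is an $n$-tail, \emph{secures $D$ at $m$} iff $\vec p/S_{<m}$ lies in $D$ for every extension $S_{<m}$ which realizes $w$ and obeys $\vec p$. This remains true if we increase $w$, $\vec p$ or $m$. The pair \emph{secures} $D$ if it does so at some $m$.

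\begin{lemma}
\label{property} The Prikry property. \newline
Let $D_0,D_1\in V[\cG]$ be open subsets of $\bP^\xi$ whose union is dense, and let $S_{<n}$ be a $\xi$-path. Then every pair $(w,\vec p)$ has an extension which secures $D_0$ or $D_1$.
\end{lemma}

\pf
Call a pair \emph{bad} if it has no such extension, and suppose that $(w,\vec p)$ is bad. Write $w=(w_n,\dot w)$, where $w_n\in\bS_n(\xi)$. We claim that for $U_n$-almost every $\sigma$, the condition $w_n\vee p_n(\sigma)$ forces $(\dot w,\vec p/S_{<n+1})$ to be bad.

Otherwise there is $A\subseteq A_n$ in $U_n$ such that for each $\sigma\in A$ some $x_\sigma\geq w_n\vee p_n(\sigma)$ forces that an extension $(\dot w_\sigma,\vec p_\sigma)$ of this pair secures $D_{i_\sigma}$ at $m_\sigma$. By Claim \ref{factor} we may assume that $\dot w_\sigma$ is an $\bS_n(\xi)$-name, and that $x_\sigma=v_\sigma\vee t_\sigma$ with $v_\sigma\geq w_n$ and $t_\sigma\geq p_n(\sigma)$. There are fewer than $\kappa$ possibilities for $(v_\sigma,\dot w_\sigma)$, $i_\sigma$ and $m_\sigma$. So we may shrink $A$ and assume that they have constant values $w'\geq w$, $i$ and $m$.

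Define an $n$-tail $\vec p\,'\geq\vec p$ as follows. Let $A'_n=A$, and let $p'_n(\sigma)=t_\sigma$ for $\sigma\in A$ and $p'_n(\sigma)=p_n(\sigma)$ otherwise. Beyond $n$, the tail follows $\vec p_\sigma$ if $x_\sigma\in S_n$ for some $\sigma\in A$, and follows $\vec p$ if there is no such $\sigma$. This makes sense because the conditions $x_\sigma$ are pairwise incompatible. Now $(w',\vec p\,')$ secures $D_i$ at $m$, contrary to badness. This proves the claim.

Apply the claim at every level $k\geq n$ and shrink the sets $A_k$ accordingly. We get $\vec p^{\,*}\geq\vec p$ such that $(\emptyset,\vec p/S_{<m})$ is bad whenever $S_{<m}$ realizes $w$ and obeys $\vec p^{\,*}$. Take such a path $S_{<m_0}$. Since $D_0\cup D_1$ is dense and $S_{<m_0}$ is generic, this path has an extension $S_{<m}$ which obeys $\vec p^{\,*}$ and for which some $m$-tail $\vec p\,'\geq\vec p^{\,*}/S_{<m}$ lies in $D_0$ or in $D_1$. Then $(\emptyset,\vec p\,')$ secures that set at $m$, a contradiction.
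\qedref{property}

Combining the lemma with the closure of the tails and the size of $\bW_n^\xi$, we obtain:
\begin{enumerate}
\item[$(\dagger)$] Given $\mu_n$ many pairs $(D_0,D_1)$ as above, every $n$-tail has an extension $\vec p$ such that for each of these pairs, densely many $w\in\bW^\xi_n$ have the property that $(w,\vec p)$ secures $D_0$ or $D_1$.
\end{enumerate}

\begin{corollary}
\label{cardinals} The cardinal structure. \newline
The forcing $\bP^\xi$ makes $\langle\mu_k:2\leq k<\omega\rangle$ a sequence of consecutive cardinals with supremum $\kappa$, and it forces $2^{\mu_k}=\mu_{k+1}$ for every $k\geq2$.
\end{corollary}

\pf
Let $\dot x$ be a name for a subset of $\mu_k$, and consider a condition of length $n\geq k$. Apply $(\dagger)$ to the sets of conditions which force $\alpha\in\dot x$ and $\alpha\notin\dot x$, for $\alpha<\mu_n$. The resulting condition forces that $x$ can be computed from $\langle S_l\restriction\xi:l\geq n\rangle$ over $V[\cG,S_{<n}]$. So every subset of $\mu_k$ belongs, for some $n\geq k$, to this extension of $V[\cG,S_{<n}]$ by a forcing of size $\xi$. In each of these countably many models, $\mu_k$ is a cardinal and $2^{\mu_k}=\mu_k^+=\mu_{k+1}$.
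\qedref{cardinals}

\begin{theorem}
\label{limit} Chang's conjecture at the limit. \newline
There are an inaccessible $\xi<\kappa$ and a condition in $\bQ\ast\dot\bP^\xi$ which forces the following. For every $F:\kappa^{<\omega}\to\kappa$ there is a set $X\supseteq\mu_2$, closed under $F$, such that $|X\cap\mu_{k+1}|=\mu_k$ for every $k\geq2$.
\end{theorem}

\pf
For $k\geq2$, call $t$ a \emph{$k$-pattern} iff $\mu_2\subseteq t\subseteq\mu_k$ and $|t\cap\mu_{i+1}|=\mu_i$ whenever $2\leq i<k$. Given $F$, let $T_F$ be the tree of pairs $(k,t)$ such that $t$ is a $k$-pattern and $(F``t^{<\omega})\cap\mu_k\subseteq t$. The node $(k+1,t')$ is a successor of $(k,t)$ iff $t'\cap\mu_k=t$. The union of an infinite branch of $T_F$ is a set $X$ as required.

Assume towards contradiction that the theorem fails. Then for every inaccessible $\xi<\kappa$ we can fix $\bQ\ast\dot\bP^\xi$-names for a function $F^\xi$ whose tree is well-founded, and for the rank function of this tree. Fix also, in $V$, an $\bS_{<k}$-name for an enumeration $\langle\tau_k(\alpha):\alpha<\kappa\rangle$ of the bounded subsets of $\kappa$, for every $k\geq2$.

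In $V[\cG]$, let $D^\xi_{k,\alpha}$ be the set of conditions in $\bP^\xi$ which do one of the following:
\begin{enumerate}
\item[$(i)$] Force that $\tau_k(\alpha)$ is not a $k$-pattern.
\item[$(ii)$] For some specific $x$ and $y$, force that $x\in\tau_k(\alpha)^{<\omega}$ and $F^\xi(x)=y\in\mu_k\setminus\tau_k(\alpha)$.
\item[$(iii)$] Force that $(k,\tau_k(\alpha))\in T_{F^\xi}$, and decide the rank of this node.
\end{enumerate}
Each $D^\xi_{k,\alpha}$ is dense and open. Call a $2$-tail $\vec p$ \emph{adequate} for $\xi$ iff for every $\xi$-path $S_{<n}$, every $k$ and every $\alpha<\mu_n$, there are densely many $w\in\bW^\xi_n$ such that $(w,\vec p/S_{<n})$ secures $D^\xi_{k,\alpha}$. Every $2$-tail has an adequate extension. To see this, apply $(\dagger)$ for $n=2,3,\ldots$ in turn. Step $n$ changes only the coordinates from $n$ on, so each coordinate is changed finitely often.

\medskip\noindent\emph{Diagonalization.}
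We claim that there are, in $V$, a condition $q\in\bQ$ and tails $\vec p^{\,\xi}=\langle(\dot A^\xi_k,\dot p^{\,\xi}_k):k\geq2\rangle$ for all inaccessible $\xi<\kappa$, such that:
\begin{enumerate}
\item[$(\alpha)$] $q^\xi=\langle\dot p^{\,\xi}_k:k\geq2\rangle$.
\item[$(\beta)$] $q$ forces that $\vec p^{\,\xi}$ is an adequate tail for $\xi$.
\item[$(\gamma)$] $\bS_{<k}$ forces that $\dot A^\xi_k\in\cF_k(q)$.
\end{enumerate}
We build conditions $q[\zeta]\in\bQ$ for $\zeta<\kappa$, increasing in every coordinate, so that coordinate $\xi$ does not change after step $\xi+1$. At a limit $\zeta$ the coordinates below $\zeta$ have stabilized, and at the other coordinates we use the closure of $\bQ^\xi$.

Suppose that $q[\xi]$ is given and $\xi$ is inaccessible. In an extension by a generic $\cG$ containing $q[\xi]$, choose an adequate $\vec p^{\,\xi}$ whose pure conditions extend those of $q[\xi]^\xi$. This tail is coded by a subset of $\kappa$, so it belongs to $V$. Any $\kappa$ members of $\cG$ have an upper bound in $\cG$, and $\bS_{<k}$ has size at most $\kappa$. So some $q[\xi+1]\geq q[\xi]$ satisfies $(\beta)$ and $(\gamma)$ for this $\xi$. Changing it on a bounded set, we may assume that it extends $q[\xi]$ in every coordinate, agrees with $q[\xi]$ below $\xi$, and satisfies $(\alpha)$ at $\xi$. If $\xi$ is not inaccessible, let $q[\xi+1]=q[\xi]$. In the end let $q^\xi=q[\xi+1]^\xi$. Then $q$ extends every $q[\zeta]$, and the claim follows.

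\medskip\noindent\emph{Iterating the Chang hulls.}
Fix a generic $\cG$ containing $q$. Let $\langle S_n:2\leq n<\omega\rangle$ be generic over $V[\cG]$ for the finite support limit of the forcings $\bS_{<n}$. Pass to a further extension in which $\lambda$ is countable.

Let $(M_2,e_2)=(V_\lambda,\jmath\restriction V_\lambda)$, and let $X_2$ be a $2$-Chang hull of this pair. Given $(M_n,e_n)$ and $X_n$, apply Theorem \ref{step} to $S_n$ and $q_n$, and call the result $(M_{n+1},e_{n+1})$ and $X_{n+1}$. This is legitimate because, by induction, $M_n$ has the same subsets of $\kappa$ as $V[S_{<n}]$, and hence as $V[\cG,S_{<n}]$. Since $e_{n+1}$ extends $e_n\circ e_n$, the stretch of a set from $M_n$ is the same in all the later pairs.

We have $\kappa\in e_n(A)$ for every $A\in\cF_n(q)$. For $n=2$ this is the definition of $U$. If $\kappa\in e_n(A)$ then both $\kappa$ and $e_n(\kappa)$ belong to $e_{n+1}(A)$, so $\kappa\in e_{n+1}(B_n(A,q))$ by Theorem \ref{step}$(c)$.

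Let $O_m$ be the set of inaccessible cardinals $\xi<\kappa$ of $V$ such that $S_{<m}$ obeys $\vec p^{\,\xi}$. We claim that
\begin{equation}
\label{obey}
\kappa\in O_m^\infty\text{ for every }m.
\end{equation}
Let $\vec A_k=\langle A^\xi_k:\xi\in O_2\rangle$ and $C_k=\{(\xi,\sigma):\sigma\in A^\xi_k,\ q_k(\xi,\sigma)\in S_k\}$. By $(\gamma)$ and the previous paragraph, $\kappa\in e_k(\vec A_k)(\xi)$ for every $\xi\in O_2$. Applying $e_k$, and noting that $\kappa\in e_k(O_2)$, we get $e_k(\kappa)\in e_{k+1}(\vec A_k)(\kappa)$. Together with Theorem \ref{step}$(c)$, this gives $(\kappa,e_k(\kappa))\in C_k^\infty$. By $(\alpha)$, the set $O_m$ consists of those $\xi\in O_2$ which are in the domain of $C_k$ for every $k\in[2,m)$. So \eqref{obey} follows from \eqref{stretch}.

\medskip\noindent\emph{A well-founded relation.}
We code the conditions of each $\bS_{<m}$ by ordinals below $\kappa$, and we let $(m,r,\vec p^{\,\xi})$ stand for the triple whose last entry is the canonical name for $\vec p^{\,\xi}/S_{<m}$. A \emph{witness} is a tuple $v=(\xi,m,r,k,\alpha)$ such that $(m,r,\vec p^{\,\xi})$ is a condition which belongs to $D^\xi_{k,\alpha}$ by clause $(iii)$. Let $v'\,R\,v$ iff the rank decided by $v'$ is smaller than the rank decided by $v$. Then $R$ is a well-founded relation on $V_\kappa$ in $V[\cG]$, and hence it belongs to $V$.

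For $\xi\in O_m$, let $H^\xi_m$ be the set of conditions $(m,r,\vec p^{\,\xi})$ with $r\in S_{<m}$. There is a $\bP^\xi$-generic filter which includes $H^\xi_m$ and whose path begins with $S_{<m}$. This filter also includes $H^\xi_{m'}$ for $m'<m$. Say that $(k,\alpha)$ is \emph{settled} for $\xi$ at $m$ iff $H^\xi_m$ meets $D^\xi_{k,\alpha}$. Define a partial function $F_m$ by letting $F_m(\xi,x)=y$ iff some member of $H^\xi_m$ forces $F^\xi(x)=y$. The following statements hold in $V[\cG,S_{<m}]$ for every $\xi\in O_m$:
\begin{enumerate}
\item[(A)] For every $k$ and every $\alpha<\xi^{+m}$, there are densely many $w\in\bW^\xi_m$ such that $(w,\vec p^{\,\xi}/S_{<m})$ secures $D^\xi_{k,\alpha}$ at some $m'\geq k$.
\item[(B)] If $n\leq m$, the pair $(w,\vec p^{\,\xi}/S_{<n})$ secures $D^\xi_{k,\alpha}$ at $m$, and $S_{<m}$ realizes $w$, then $(k,\alpha)$ is settled for $\xi$ at $m$.
\item[(C)] Suppose that $(k,\alpha)$ is settled for $\xi$ at $m\geq k$, that $t=\tau_k(\alpha)$ is a $k$-pattern, and that there is no $x\in t^{<\omega}$ with $F_m(\xi,x)\in\xi^{+k}\setminus t$. Then there is a witness $(\xi,m,r,k,\alpha)$ with $r\in S_{<m}$.
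\item[(D)] Suppose that $v=(\xi,m_0,r,k,\alpha)$ and $v'=(\xi,m_1,r',k+1,\alpha')$ are witnesses, where $m_0,m_1,k+1\leq m$, $r\in S_{<m_0}$ and $r'\in S_{<m_1}$. If $\tau_{k+1}(\alpha')\cap\xi^{+k}=\tau_k(\alpha)$ then $v'\,R\,v$.
\end{enumerate}
Indeed, (A) is adequacy and (B) is the definition of securing. For (C) and (D), look at the extension by the $\bP^\xi$-generic filter mentioned above.

Each of the notions which appear in (A)--(D) is given by a subset of $V_\kappa^{M_m}$ which lies in $V[\cG,S_{<m}]$, and hence in $M_m$. With these subsets as predicates, (A)--(D) are first order statements. By \eqref{stretch} and \eqref{obey}, they hold in $M_m$ for $\xi=\kappa$ when all the predicates are stretched.

\medskip\noindent\emph{The contradiction.}
Let $t_k=X_k\cap(\kappa^{+k})^{M_k}$ for $k\geq2$. By Theorem \ref{step}, for every $m\geq k$ we have $t_k=X_m\cap(\kappa^{+k})^{M_m}$, and $t_k$ is a $k$-pattern for $\xi=\kappa$ in $M_m$. Since $t_k\in M_k$, there is $\alpha_k<\lambda$ with $t_k=\tau_k^\infty(\alpha_k)$.

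Fix $k$. The cardinals $(\kappa^{+n})^{M_n}$ are cofinal in $\lambda$ by Theorem \ref{step}$(b)$, so we can choose $n$ with $\alpha_k<(\kappa^{+n})^{M_n}$. The sequence $\langle S_l:l\geq n\rangle$ is generic over $M_n$ for $\bW^\kappa_n$. So it contains a member $w$ of the dense set given by (A) for $(k,\alpha_k)$; let $m\geq k$ be the level at which the securing takes place. The stretch of the function $\xi\mapsto S_l\restriction\xi$ takes the value $S_l$ at $\kappa$, by Theorem \ref{step}$(c)$. Hence $w$ is realized in the stretched sense, and by (B) the pair $(k,\alpha_k)$ is settled for $\kappa$ at $m$.

Let $x\in t_k^{<\omega}$, and suppose that $F_m^\infty(\kappa,x)$ is defined. This value is $e_m^l(F_m)(\kappa,x)$ for every large enough $l$. The hull $X_m$ contains $\kappa$, $x$ and the range of $e_m$, so the value belongs to $X_m$. In particular it is not in $\kappa^{+k}\setminus t_k$. By (C) there is a stretched witness $v_k=(\kappa,m,r,k,\alpha_k)$ with $r\in S_{<m}^\infty$.

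Now (D) shows that $v_{k+1}\,R^\infty\,v_k$ for every $k\geq2$. But $R^\infty$ is well-founded in $V$ by Lemma \ref{wf}, and therefore in every extension of $V$. This is the desired contradiction.
\qedref{limit}

\par\noindent\emph{Proof of Theorem \ref{main}}. \newline
Force with $\bQ\ast\dot\bP^\xi$ above the condition given by Theorem \ref{limit}, and then with $\Col(\omega,\mu_2)$. By Corollary \ref{cardinals}, in the resulting model $\aleph_k=\mu_{k+2}$ for $k>0$, $\aleph_\omega=\kappa$, and GCH holds below $\aleph_\omega$. The principle $\CC_\omega$ holds by Lemma \ref{down}.
\qedref{main}

\section{Open problems}

We obtained each finite instance of Chang's conjecture from I3, and we used I2 only in Lemma \ref{wf}. We have no reason to think that either assumption is optimal.

\begin{question}
\label{q1} Is $\CC_\omega$ consistent relative to I3? Is $\CC_4$ consistent relative to a single huge cardinal?
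\end{question}

Passing from the finite instances to the infinite one required a separate argument, based on well-foundedness. It is natural to ask whether this reflects a real gap.

\begin{question}
\label{q2} Is it consistent that $\CC_n$ holds for every $n\in\omega$ while $\CC_\omega$ fails? Can $\aleph_\omega$ even fail to be J\'onsson in such a model?
\end{question}

The proof of Claim \ref{sharp} uses cardinal arithmetic, and some assumption of this kind is necessary, since a Magidor cardinal lies above the continuum. Our construction also depends on GCH, through Lemma \ref{diamond}.

\begin{question}
\label{q3} Is $\CC_\omega$ consistent with $\aleph_\omega$ being a strong limit cardinal and $2^{\aleph_\omega}>\aleph_{\omega+1}$?
\end{question}

Finally, the embedding is squared at each step of our induction, so nothing is left of it after $\omega$ steps.

\begin{question}
\label{q4} Is it consistent that every algebra on $\aleph_{\omega+\omega}$ has a subalgebra $X$ such that $|X\cap\aleph_{\alpha+1}|=\aleph_\alpha$ for every $\alpha<\omega+\omega$?
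\end{question}

\begin{thebibliography}{99}

\bibitem{BG} O. Ben-Neria and S. Garti, \emph{J\'onsson and Magidor filters}, arXiv:2503.13744.

\bibitem{BF} A. D. Brooke-Taylor and S.-D. Friedman, \emph{Large cardinals and gap-1 morasses}, Ann. Pure Appl. Logic \textbf{159} (2009).

\bibitem{Co} P. Corazza, \emph{Lifting elementary embeddings $j:V_\lambda\to V_\lambda$}, Arch. Math. Logic \textbf{46} (2007).

\bibitem{Cu} J. Cummings, \emph{Iterated forcing and elementary embeddings}, Handbook of Set Theory, Springer, 2010.

\bibitem{Di} V. Dimonte, \emph{I0 and rank-into-rank axioms}, Boll. Unione Mat. Ital. \textbf{11} (2018).

\bibitem{EH} P. Erd\H{o}s and A. Hajnal, \emph{On a problem of B. J\'onsson}, Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. \textbf{14} (1966).

\bibitem{Es} M. Eskew, \emph{On a strengthening of J\'onssonness for $\aleph_\omega$}, arXiv:1910.05834.

\bibitem{EsH} M. Eskew and Y. Hayut, \emph{On the consistency of local and global versions of Chang's Conjecture}, Trans. Amer. Math. Soc. \textbf{370} (2018).

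\bibitem{ES} M. Eskew and M. Shioya, \emph{Chang's Conjectures and Easton collapses}, arXiv:2402.09917.

\bibitem{F82} M. Foreman, \emph{Large cardinals and strong model theoretic transfer properties}, Trans. Amer. Math. Soc. \textbf{272} (1982).

\bibitem{F10} M. Foreman, \emph{Ideals and generic elementary embeddings}, Handbook of Set Theory, Springer, 2010.

\bibitem{Fr} S.-D. Friedman, \emph{Large cardinals and $L$-like universes}, Set Theory: Recent Trends and Applications, Quaderni di Matematica \textbf{17}.

\bibitem{GH} S. Garti and Y. Hayut, \emph{Magidor cardinals}, J. Math. Soc. Japan \textbf{70} (2018); arXiv:1508.04903.

\bibitem{GH2} S. Garti and Y. Hayut, \emph{The first omitting cardinal for Magidority}, arXiv:1801.00239.

\bibitem{GHS} S. Garti, Y. Hayut and S. Shelah, \emph{On the verge of inconsistency: Magidor cardinals and Magidor filters}, Israel J. Math. \textbf{220} (2017).

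\bibitem{Gi} M. Gitik, \emph{Prikry-type forcings}, Handbook of Set Theory, Springer, 2010.

\bibitem{Gr} J. Gregory, \emph{Higher Souslin trees and the generalized continuum hypothesis}, J. Symbolic Logic \textbf{41} (1976).

\bibitem{Ha} Y. Hayut, \emph{Magidor--Malitz reflection}, Arch. Math. Logic \textbf{56} (2017).

\bibitem{Ka} A. Kanamori, \emph{The Higher Infinite}, second edition, Springer, 2003.

\bibitem{Ku} K. Kunen, \emph{Saturated ideals}, J. Symbolic Logic \textbf{43} (1978).

\end{thebibliography}

\end{document}
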